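\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}

\title[Optimal Gevrey regularity in composite materials]{Optimal Gevrey regularity for divergence form parabolic and elliptic systems from composite materials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study parabolic and elliptic systems in divergence form whose coefficients jump across finitely many interfaces. The interfaces may move in time, be arbitrarily close, or touch. When the interfaces, coefficients, and data are analytic, or only Gevrey of order $2$, we prove that every weak solution is piecewise Gevrey of order $2$ in space and time, uniformly in the distance between the interfaces. The order $2$ is optimal, so piecewise analyticity fails at contact points. If the data are analytic and the interfaces are at least $\varepsilon$ apart, the spatial derivatives of order $i$ are bounded by $N^{i+1}i!\min\{i,\varepsilon^{-1/2}\}^{i}$. Two balls attain this bound for all $i$ and all small $\varepsilon$, in every dimension. For the conductivity equation in the plane, we show that the exact Gevrey order at any analytic contact of order $m$ is $m/(m-1)$.
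\end{abstract}

\maketitle

\section{Introduction}

This paper deals with second-order parabolic and elliptic systems in divergence form that model composite materials. The coefficients are smooth in each of finitely many subdomains and jump across the interfaces. Our aim is to determine exactly how regular the solutions are in each subdomain when the interfaces, the coefficients, and the data are analytic and the interfaces are allowed to touch.

Solutions of elliptic systems with analytic coefficients are analytic, also up to an analytic boundary \cite{mn}. This theorem and its Gevrey version remain true on both sides of an isolated interface; see, for instance, \cite[Appendix C]{gms}. The constants in these results degenerate when two interfaces approach each other, which is the usual situation in a densely packed composite.

The search for estimates that survive this limit was prompted by the computations in \cite{basl}. Bonnetier and Vogelius \cite{bv} proved that the gradient is bounded for two touching disks. Li and Vogelius \cite{lv} obtained piecewise $C^{1,\delta}$ estimates for scalar equations and general subdomains, independent of the distance between the interfaces. Li and Nirenberg \cite{ln} treated elliptic systems, and the range of $\delta$ was enlarged in \cite{dx1}. Dong and Xu \cite{dx2} proved Lipschitz and piecewise $C^{1,\delta}$ estimates for parabolic systems with time-dependent interfaces. Their Lipschitz estimate is the starting point of the present work.

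Li and Vogelius also asked how much more regularity there is. They showed piecewise smoothness for two touching disks in a large domain. For circular inclusions this was extended by Dong and Zhang \cite{dz} and by Dong and Li \cite{dl}. For general subdomains, uniform estimates of each fixed order were obtained by Dong and Xu \cite{dx3} for parabolic systems with time-independent interfaces, and by Kim \cite{kim} for elliptic systems. See \cite{dy} for a recent survey of the area. These general results do not track the growth of the constants with the order of the derivative. As far as we know, it has remained open whether solutions are piecewise analytic and, if they are not, what takes the place of analyticity.

We answer both questions. Theorem \ref{thm1} shows that solutions are piecewise Gevrey of order $2$, jointly in space and time. This holds for systems, in every dimension, and for any finite number of moving or touching interfaces. Theorem \ref{thm2} gives the dependence of the derivatives on the distance between the interfaces and on their order of contact. Theorems \ref{thm balls}--\ref{thm generic} show that these bounds are sharp. In particular, analyticity fails for two touching balls with constant conductivities. It fails at every isolated analytic contact of isotropic conductors in the plane, and at generic nondegenerate contacts in higher dimensions. The situation resembles that of the Baouendi--Goulaouic operator \cite{bg}, although our systems are uniformly parabolic or elliptic.

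The classical proofs of analyticity differentiate along the boundary, but in general no smooth frame is tangent to two touching interfaces. We instead fill each layer with \emph{leaves}, which are convex combinations of the two interfaces that bound it. They are the integral surfaces of the vector fields used in \cite{dx3}. At each point we differentiate in the coordinates that flatten the leaf through that point. Two leaves at distance $r$ do not cross, so their slopes differ by $O(\sqrt r)$, a fact already used in \cite{lv}. Changing the slope by $\theta$ changes a derivative of order $k$ by a relative amount of about $k\theta$. Hence, on a cylinder of size $r\ll k^{-2}$, a tangential derivative of order $k$ almost solves a homogeneous transmission problem. The Lipschitz estimate then yields one more derivative at the price of a factor comparable to $k^{2}$.

Two difficulties arise in carrying this out. The errors involve derivatives of higher order than the one being estimated, so we bound all orders at once rather than by induction. Also, on a cylinder of size $k^{-2}$ a time derivative would cost $k^{4}$. We therefore use weights for which pure time derivatives are handled on the much larger cylinders of size $k^{-1}$.

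The lower bounds rest on classical ideas. For balls we use Neumann's line images (see \cite{lin}), which become positive when written as dipole densities. In the plane, the two Schwarz reflections compose to a germ with a parabolic fixed point, and we place poles along one of its orbits. Genericity follows from a potential-theoretic argument of the kind P\'erez-Marco \cite{pm} used for normal forms.

Unless stated otherwise, $N$ is a constant that may change from line to line. It never depends on the distance between the interfaces or on the order of differentiation.

Section \ref{sec results} contains the setting and the main results. In Section \ref{sec prelim} we introduce the weights and compare derivatives along different leaves. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{sec upper}, and Theorems \ref{thm balls}--\ref{thm generic} in Section \ref{sec lower}. The Appendix contains a qualitative estimate for a single interface.

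\section{Problem formulation and main results}\label{sec results}

\subsection{Problem formulation}

Let $d\ge2$. We write points of $\bR^{d+1}$ as $z=(t,x)=(z',x^d)$, where $z'=(t,x')$, and set $Q_r=(-r,r)^{d+1}$ and $Q_r'=(-r,r)^{d}$. Let
$$h_1\le h_2\le\dots\le h_M$$
be functions on $Q_2'$, and put $h_0=-\infty$ and $h_{M+1}=+\infty$. The \emph{layers} and the \emph{gaps} are
$$\cQ_l=\{z\in Q_2:\ h_{l-1}(z')<x^d<h_l(z')\},\qquad w_l=h_{l+1}-h_l\ge0,$$
for $1\le l\le M+1$ and $1\le l<M$, respectively. This is the local description of a composite used in \cite{lv,dx2}, except that the gaps may vanish. We consider the system
\begin{equation}\label{system}
-u_t+D_\alpha(A^{\alpha\beta}D_\beta u+B^\alpha u)+\hat B^\alpha D_\alpha u+Cu=\Div g+f
\end{equation}
for $u$ with values in $\bR^n$. Repeated indices are summed from $1$ to $d$, and for some $\nu>0$,
\begin{equation}\label{ellip}
A^{\alpha\beta}_{pq}\,\zeta^p_\alpha\zeta^q_\beta\ge\nu|\zeta|^2\qquad\text{for all }\zeta\in\bR^{n\times d}.
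\end{equation}
Weak solutions belong to $\mathcal H^1_2$, that is, $u,Du\in L_2$ and $u_t\in\mathbb H_2^{-1}$, as in \cite{dx2}. Elliptic systems are the special case in which nothing depends on $t$.

We say that $\varphi\in G^s(K_0)$ if every derivative of $\varphi$ of order $k\ge0$, in all of its variables, is bounded by $K_0^{k+1}(k!)^s$. The case $s=1$ is analyticity.

\begin{assumption}[$s$]\label{ass data}
Let $s\in[1,2]$, $K_0\ge1$, and $F\ge0$. Each $h_l$ belongs to $G^s(K_0)$ on $Q_2'$. In each layer, $A,B,\hat B,C$ are restrictions of functions in $G^s(K_0)$ on $Q_2$, and the extension of $A$ satisfies \eqref{ellip}. In each layer, $f$ and $g$ are restrictions of functions in $F\cdot G^s(K_0)$ on $Q_2$.
\end{assumption}

\begin{assumption}[$m,\varepsilon$]\label{ass gap}
Let $m\ge2$ be an integer and $\varepsilon\in[0,1]$. In $Q_1'$, each gap satisfies
$$w_l\ge\varepsilon,\qquad |D_{x'}^bw_l|\le K_0\,w_l^{1-b/m}\quad\text{for }1\le b<m.$$
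\end{assumption}

For $m=2$ the second condition is automatic after enlarging $K_0$; see \eqref{glaeser}. For even $m$ it holds, for example, when $w_l=\varepsilon+|x'|^m$.

\subsection{Main results}

Our first theorem requires nothing of the gaps.

\begin{theorem}\label{thm1}
Let Assumption \ref{ass data} hold with $s=2$, and let $u\in\mathcal H^1_2(Q_2)$ be a weak solution of \eqref{system}. Then $u$ is smooth in each $\cQ_l\cap Q_{1/2}$, and there
$$|D_t^jD_x^iu|\le N^{i+j+1}(i!)^2(j!)^2\big(\|u\|_{L_2(Q_2)}+F\big)\qquad\text{for all }i,j\ge0,$$
where $N=N(n,d,M,\nu,K_0)$.
\end{theorem}

It is the case $s=m=2$, $\varepsilon=0$ of the following result. Set
\begin{equation}\label{kappa}
\varkappa_i=\max\Big\{i^{s-1},\ \min\big\{i^{1/(m-1)},\ \varepsilon^{-1/m}\big\}\Big\},\qquad i\ge1,
\end{equation}
with $\varkappa_0=1$ and $0^{-1/m}=\infty$.

\begin{theorem}\label{thm2}
Let Assumptions \ref{ass data} and \ref{ass gap} hold, and let $u\in\mathcal H^1_2(Q_2)$ be a weak solution of \eqref{system}. Then in each $\cQ_l\cap Q_{1/2}$,
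\begin{equation}\label{main est}
|D_t^jD_x^iu|\le N^{i+j+1}\,i!\,\varkappa_i^{\,i}\,(j!)^2\big(\|u\|_{L_2(Q_2)}+F\big)\qquad\text{for all }i,j\ge0,
\end{equation}
where $N=N(n,d,M,\nu,K_0,m)$.
\end{theorem}

\begin{remark}
For analytic data and gaps of size at least $\varepsilon$, taking $s=1$ and $m=2$ gives
\begin{equation}\label{two regimes}
|D_x^iu|\le N^{i+1}\,i!\,\min\{i,\varepsilon^{-1/2}\}^i\big(\|u\|_{L_2(Q_2)}+F\big).
\end{equation}
So the spatial radius of analyticity is at least $\sqrt\varepsilon/N$, even in a layer of thickness $\varepsilon$. The factor $(j!)^2$ in \eqref{main est} is already optimal for the heat equation. The theorems apply to linear elasticity: adding a small constant multiple of the null Lagrangian $(\operatorname{tr}\zeta)^2-\operatorname{tr}(\zeta^2)$ leaves the system unchanged and yields \eqref{ellip}.
\end{remark}

The remaining theorems concern elliptic problems. Derivatives at a point of an interface are taken from the lowest layer. First, \eqref{two regimes} is sharp in both $i$ and $\varepsilon$.

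\begin{theorem}\label{thm balls}
Let $d\ge2$, $\varepsilon\in[0,1/4]$, and $a_0\in(0,\infty)\setminus\{1\}$. Let $B^\pm$ be the unit balls centered at $(0',\pm(1+\varepsilon/2))$, and let $a=a_0$ in $B^+\cup B^-$ and $a=1$ elsewhere. There is a weak solution of $\Div(aDu)=0$ in $\{|x|<1/2\}$, with $L_2$ norm at most $1$, such that
$$|D_d^iu(0',-\varepsilon/2)|\ge c^{\,i+1}\,i!\,\min\{i,\varepsilon^{-1/2}\}^i\qquad\text{for all }i\ge1,$$
where $c=c(d,a_0)>0$.
\end{theorem}

In the plane we find the exact regularity at every analytic contact.

\begin{theorem}\label{thm plane}
Let $d=M=2$. Let $h_1\le h_2$ be analytic near $0$, with $h_l(0)=h_l'(0)=0$, and let $h_2-h_1$ vanish at $0$ to the exact order $m$. Let $a$ equal a positive constant $a_l$ in the $l$-th layer, with $a_1\ne a_2$ and $a_3\ne a_2$. Then every weak solution of $\Div(aDu)=0$ near $0$ is piecewise Gevrey of order $m/(m-1)$ near $0$, and there is a solution with
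$$\limsup_{i\to\infty}\Big(\frac{|D^iu(0)|}{(i!)^{m/(m-1)}}\Big)^{1/i}>0.$$
\end{theorem}

Finally, the order $2$ is not special to balls. Let $h_1^*,h_2^*$ and $A_1^*,A_2^*,A_3^*$ be the interfaces and coefficients of Theorem \ref{thm balls} with $\varepsilon=0$, regarded as a diagonal system.

\begin{theorem}\label{thm generic}
Let $h_1,h_2$ be analytic near $0\in\bR^{d-1}$, with $h_l(0)=0$, $Dh_l(0)=0$, and $D^2(h_2-h_1)(0)$ positive definite. Let $A_1,A_2,A_3$ be analytic near $0\in\bR^d$ and satisfy \eqref{ellip}. For $\tau\in[0,1]$, consider the interfaces $(1-\tau)h_l+\tau h_l^*$ and the coefficients $(1-\tau)A_l+\tau A_l^*$ in the $l$-th layer. For all $\tau$ outside a polar set, the corresponding system $D_\alpha(A^{\alpha\beta}D_\beta u)=0$ has a solution near $0$ with
$$\limsup_{i\to\infty}\frac{\log|D^iu(0)|}{i\log i}=2.$$
\end{theorem}

Polar sets have Hausdorff dimension zero. With $A_l=A_l^*$, the theorem covers the conductivity equation for generic strictly convex analytic inclusions. For $d\ge3$ we do not know whether the exceptional set is then empty.

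\section{Preliminaries}\label{sec prelim}

In Sections \ref{sec prelim} and \ref{sec upper}, Assumptions \ref{ass data} and \ref{ass gap} are in force and $N=N(n,d,M,\nu,K_0,m)$.

\subsection{Notation and definitions}

For a multi-index $\gamma=(\gamma_0,\dots,\gamma_d)$ we write $\partial^\gamma=D_t^{\gamma_0}D_1^{\gamma_1}\cdots D_d^{\gamma_d}$ and
$$j=\gamma_0,\qquad i=\gamma_1+\dots+\gamma_d,\qquad|\gamma|=i+j,\qquad\langle\gamma\rangle=i+2j.$$
The unit multi-indices are $e_0,\dots,e_d$. We call $\gamma$ \emph{tangential} if $\gamma_d=0$. The upper trace minus the lower trace of $\varphi$ on an interface is denoted by $[\varphi]$. We set $P_r=(-r^2,0]\times(-r,r)^d$ and $P_r'=(-r^2,0]\times(-r,r)^{d-1}$. We freely use that Gevrey classes are stable under products, differentiation, and composition, with control of the constants \cite[\S1.4]{rod}.

A \emph{leaf} is a function on $Q_2'$ of one of the forms
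$$h_1-c,\qquad(1-\lambda)h_l+\lambda h_{l+1},\qquad h_M+c,$$
where $c\ge0$, $\lambda\in[0,1]$, and $1\le l<M$. The difference $E$ of two leaves satisfies
\begin{equation}\label{diff leaves}
\pm E=c+\sum_l\lambda_lw_l,\qquad c\ge0,\quad\lambda_l\in[0,1].
\end{equation}
Such a function has one sign in $Q_2'$ and bounded first and second derivatives. By Taylor's formula,
\begin{equation}\label{glaeser}
|E_t|+|D_{x'}E|\le N|E|^{1/2}\qquad\text{in }Q_1'.
\end{equation}

\subsection{Some auxiliary estimates}

We use the following form of the Lipschitz estimate of Dong and Xu. It is contained in \cite[Theorem 2.1 and Lemmas 3.4, 4.1, 4.5]{dx2}, combined with Caccioppoli's inequality.

\begin{lemma}\label{lem lip}
Consider at most $M$ strictly ordered interfaces over $P_1'$, whose first and second derivatives are bounded by $K_1$. Suppose that \eqref{ellip} holds and that, in each layer, the coefficients of \eqref{system} are restrictions of functions with $C^1(P_1)$ norm at most $K_1$. Suppose that $|f|\le F_1$ and that, in each layer, $g$ is the restriction of a function with $C^1(P_1)$ norm at most $F_1$. Then every weak solution $v\in\mathcal H_2^1(P_1)$ satisfies
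$$\sup_{P_{1/2}}|v|+\sup_{(t,x),(t_1,x_1)\in P_{1/2}}\frac{|v(t,x)-v(t_1,x_1)|}{|t-t_1|^{1/2}+|x-x_1|}\le N\big(\|v\|_{L_2(P_1)}+F_1\big),$$
where $N$ depends only on $n,d,M,\nu$, and $K_1$.
\end{lemma}

The next lemma is a crude version of the classical theory and is proved in the Appendix. It is used only to know that a certain supremum is finite.

\begin{lemma}\label{lem crude}
Suppose that $h_1<\dots<h_M$ and that $u\in\mathcal H_2^1(Q_{3/2})$ solves \eqref{system}. Then $u$ is smooth up to the interfaces in each layer, and $|\partial^\gamma u|\le C^{|\gamma|+1}(|\gamma|!)^4$ in each $\cQ_l\cap Q_1$. Here $C$ may depend on $u$ and on the gaps.
\end{lemma}

We now define the weights. By \eqref{kappa}, the sequence $\varkappa_i$ is nondecreasing, $\varkappa_i/i$ is nonincreasing for $i\ge1$, and $i^{s-1}\le\varkappa_i\le i$ for $i\ge1$. For parameters $K,\Lambda\ge1$ and $\eta\in[0,1]$, let
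\begin{equation}\label{weights}
\begin{split}
W_\gamma&=\exp(\eta\langle\gamma\rangle^2)\,K^{\langle\gamma\rangle}\Lambda^{\gamma_d}\,|\gamma|!\;j!\;\varkappa_1\cdots\varkappa_i,\\
\xi_\gamma&=\exp(2\eta\langle\gamma\rangle)\,K\,(|\gamma|+1)\,\varkappa_{i+1}.
\end{split}
\end{equation}
The number $\xi_\gamma$ is the cost of one more spatial derivative. The exponential factors only serve to make suprema finite, and $\eta$ will tend to zero.

\begin{lemma}\label{lem weights}
{\rm(i)} For $1\le\alpha\le d$ we have $W_{\gamma+e_\alpha}=\exp(\eta)\Lambda^{\delta_{\alpha d}}\xi_\gamma W_\gamma$. Moreover, $W_{\gamma+e_0}\le N\xi_\gamma^2W_\gamma$, and $W_{\gamma+e_0}\ge\xi_\gamma^2W_\gamma$ if $i=0$. For $0\le\alpha\le d$ we have $\xi_\gamma\le\xi_{\gamma+e_\alpha}\le N\xi_\gamma$.

{\rm(ii)} For $\sigma\le\gamma$,
\begin{equation}\label{leibniz}
\binom\gamma\sigma(|\sigma|!)^s\,W_{\gamma-\sigma}\le(4/K)^{|\sigma|}W_\gamma.
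\end{equation}
\end{lemma}

\begin{proof}
Part (i) is immediate from \eqref{weights}. For (ii), let $a=\sigma_0$, $b=|\sigma|-a$, and $k=|\gamma|$. We have
$$\binom\gamma\sigma\le\binom ja\binom ib,\qquad\frac{k!}{(k-a-b)!}\ge\frac{i!}{(i-b)!}\,a!,\qquad\varkappa_{i-b+1}\cdots\varkappa_i\ge(b!)^{s-1}.$$
Since $s\le2$, the left-hand side of \eqref{leibniz} is therefore at most
$$K^{-a-b}\,\frac{((a+b)!)^s}{(a!)^2(b!)^s}\,W_\gamma\le K^{-a-b}\binom{a+b}{a}^2W_\gamma\le(4/K)^{|\sigma|}W_\gamma.$$
The lemma is proved.
\end{proof}

The geometry enters through the following lemma. Fix $z'\in Q_1'$, and let $\psi=\psi(y',y^d)$ be a formal power series at the point $(z',0)$, with derivatives $\psi_\gamma$ at that point. For a smooth function $E$ on $Q_2'$, set
$$\psi^E(y',y^d)=\psi\big(y',\,y^d-E(y')+E(z')\big).$$

\begin{lemma}\label{lem leaf}
There is a constant $N$ with the following property. Let $K\ge N$, and suppose that $|\psi_\gamma|\le W_\gamma$ for all $\gamma$.

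{\rm(i)} If $E$ satisfies \eqref{diff leaves} and $\theta:=N\Lambda K^{-1/2}\big(1+\xi_\gamma|E(z')|\big)\le1/2$, then
$$|\psi^E_\gamma-\psi_\gamma|\le2\theta W_\gamma.$$

{\rm(ii)} If $E$ is a leaf, then $|\psi^E_\gamma|\le\exp\big(N\Lambda(|\gamma|+1)\big)W_\gamma$.
\end{lemma}

\begin{proof}
Let $\cE\psi=(E-E(z'))D_d\psi$. By Taylor's formula, $\psi^E=\sum_{p\ge0}(-\cE)^p\psi/p!$, and only finitely many terms contribute to each coefficient. By Leibniz's rule, $(\cE\psi)_\gamma$ is a combination of the $\psi_{\gamma-\sigma+e_d}$, where $\sigma\le\gamma$ is tangential and nonzero. Summing over these $\sigma$, set
$$R_\gamma=\sum_\sigma\binom\gamma\sigma|\partial^\sigma E(z')|\,\frac{W_{\gamma-\sigma+e_d}}{W_\gamma}.$$
We claim that
\begin{equation}\label{R bound}
R_\gamma\le N\Lambda K^{-1/2}\big(1+\xi_\gamma|E(z')|\big)\ \text{ in case (i)},\qquad R_\gamma\le N\Lambda(|\gamma|+1)\ \text{ in case (ii)}.
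\end{equation}

The claim implies the lemma. Indeed, a step $\gamma\mapsto\gamma-\sigma+e_d$ increases neither $|\gamma|$ nor $\langle\gamma\rangle$, and it increases $i$ by at most one. Since $\varkappa_i/i$ is nonincreasing, an index $\gamma'$ reached after $q$ steps satisfies $\xi_{\gamma'}\le(q+1)\xi_\gamma$. Hence $|(\cE^p\psi)_\gamma|$ is at most $p!\,\theta^pW_\gamma$ in case (i), and at most $(N\Lambda(|\gamma|+1))^pW_\gamma$ in case (ii). It remains to divide by $p!$ and sum.

To prove \eqref{R bound} we may take $\eta=0$, because $\langle\gamma-\sigma+e_d\rangle\le\langle\gamma\rangle$. Write $k=|\gamma|$, $\varkappa=\varkappa_{i+1}$, and $\xi=\xi_\gamma=K(k+1)\varkappa$. We split $\sigma=\sigma'+\sigma''$, where $\sigma'$ consists of $a$ time derivatives and $b$ space derivatives and $1\le a+b\le m$. The choice of $\sigma'$ is made below. We have
\begin{gather*}
W_{\gamma-\sigma+e_d}\le\Lambda\xi W_{\gamma-\sigma},\qquad\binom\gamma\sigma\le j^ai^b\binom{\gamma-\sigma'}{\sigma''},\qquad|\sigma|!\le N^{|\sigma|}|\sigma''|!,\\
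j^ai^b\,W_{\gamma-\sigma'}\le N\big(K^2(k+1)\big)^{-a}(i/\xi)^b\,W_\gamma.
\end{gather*}
Applying \eqref{leibniz} to $\sigma''\le\gamma-\sigma'$, we get
\begin{equation}\label{one term}
\binom\gamma\sigma N^{|\sigma|}(|\sigma|!)^s\,\frac{W_{\gamma-\sigma+e_d}}{W_\gamma}\le N\Lambda\Big(\frac NK\Big)^{|\sigma''|}\Theta,\qquad\Theta:=\frac{\xi\,(i/\xi)^b}{(K^2(k+1))^{a}}.
\end{equation}
For large $K$, the sum of $(N/K)^{|\sigma''|}$ over all $\sigma$ is at most $N$. In case (ii) we take $a+b=1$. Then $\Theta\le k+1$, and the claim follows.

In case (i), consider one term $\lambda w$ of \eqref{diff leaves}, evaluated at $z'$. In view of \eqref{one term}, it suffices to choose $\sigma'$ and a number $\vartheta$ such that
\begin{equation}\label{goal}
|\partial^\sigma w|\le N^{|\sigma|}(|\sigma|!)^s\,\vartheta,\qquad\lambda\vartheta\,\Theta\le K^{-1/2}(1+\xi\lambda w).
\end{equation}

{\bf Case 1: $\sigma=e_0$.} By \eqref{glaeser} we may take $\vartheta=\sqrt w$. Here $\Theta=\varkappa/K$. Since $\varkappa^2\le\xi$, we obtain $\lambda\vartheta\Theta\le K^{-1}\sqrt{\xi\lambda w}$.

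{\bf Case 2: $\sigma_0\ge1$ and $|\sigma|\ge2$.} Take $\vartheta=1$, and $(a,b)=(2,0)$ or $(1,1)$. In both cases $\Theta\le K^{-2}$.

{\bf Case 3: $\sigma_0=0$.} Take $b=\min\{|\sigma|,m\}$ and $\vartheta=w^{1-b/m}$, which is allowed by Assumptions \ref{ass data} and \ref{ass gap}. Put $\varrho=1/(K\varkappa)$, so that $i/\xi\le\varrho$. If $w^{1/m}\ge K^{1/2}\varrho$, then
$$\lambda\vartheta\Theta\le\xi\lambda w\,(\varrho w^{-1/m})^b\le K^{-1/2}\xi\lambda w.$$
Otherwise $\varepsilon^{1/m}\le w^{1/m}<1/\varkappa$, so \eqref{kappa} gives $\varkappa^{m-1}\ge i+1$. Then
$$\lambda\vartheta\Theta\le i\varrho^{b-1}(K^{1/2}\varrho)^{m-b}=\frac{i}{\varkappa^{m-1}}\,K^{(m-b)/2-(m-1)}\le K^{-1/2}.$$
Thus \eqref{goal} holds in all cases, and the lemma is proved.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec upper}

\subsection{Reduction to separated interfaces}

It is enough to prove the following proposition.

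\begin{prop}\label{main prop}
Suppose in addition that $h_1<\dots<h_M$, and let $u\in\mathcal H^1_2(Q_{3/2})$ solve \eqref{system}. Then \eqref{main est} holds with $\sup_{Q_1}|u|$ in place of $\|u\|_{L_2(Q_2)}$.
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
For small $\theta>0$, replace $h_l$ by $h_l+l\theta$, and use the given extensions of the coefficients and data in the new layers. Both assumptions still hold, with $2K_0$ in place of $K_0$. Let $u^\theta$ solve the new system in $Q_{3/2}$ with the same initial and lateral values as $u$. The coefficients and data converge boundedly and almost everywhere as $\theta\to0$. By the energy estimate, $u^\theta\to u$ in $L_2(Q_{3/2})$. Lemma \ref{lem lip} and a covering argument give
$$\sup_{Q_1}|u^\theta|\le N\big(\|u^\theta\|_{L_2(Q_{3/2})}+F\big).$$
A compact subset of $\cQ_l\cap Q_{1/2}$ lies in the $l$-th new layer when $\theta$ is small. We apply Proposition \ref{main prop} to $u^\theta$ and let $\theta\to0$ to obtain Theorem \ref{thm2}. Theorem \ref{thm1} follows by taking $s=m=2$ and $\varepsilon=0$, since then $\varkappa_i^i=i^i\le3^i\,i!$.
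\end{proof}

For the rest of this section we are in the setting of Proposition \ref{main prop}. For a leaf $H$, let
$$u^H(z',y)=u(z',H(z')+y).$$
This function solves a system of the form \eqref{system}. Its leading coefficient is $A^H=\mathcal JA\mathcal J^\top$, evaluated at $(z',H(z')+y)$, where $\mathcal J$ is the Jacobian matrix of $x\mapsto(x',x^d-H)$. In each layer, the new coefficients belong to $G^s(N)$, the new data belong to $F\cdot G^s(N)$, and \eqref{ellip} holds with constant $1/N$.

Each $z\in Q_1$ lies on the graph of exactly one leaf $H_z$. We define
$$J_\gamma(z)=\partial^\gamma u^{H_z}(z',0),\qquad\mathsf A(z)=A^{H_z}(z',0).$$
These functions are continuous up to the interfaces in each layer, and they have two values on an interface. Let $\delta(z)=\dist(z,\partial Q_1)\le1$. We denote by $W_\gamma(z)$ and $\xi_\gamma(z)$ the quantities \eqref{weights} with $K/\delta(z)$ in place of $K$. Fix $\eta\in(0,1]$ and set
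$$\Phi=F+\sup_{z\in Q_1}\ \sup_\gamma\frac{|J_\gamma(z)|}{W_\gamma(z)}.$$
By Lemma \ref{lem crude} and since $\eta>0$, we have $\Phi<\infty$. We may assume that $\Phi>0$.

We shall use one more parameter $L\ge4$. Constants denoted by $N_1$ may depend on $\Lambda$ and $L$, while those denoted by $N$ do not. Neither depends on $K$ or $\eta$. The parameter $K$ is always taken large in terms of $N_1$.

\subsection{Auxiliary lemmas}

We first show that the $J_\gamma$ satisfy the principal parts of the equation and of the transmission conditions, up to small errors.

\begin{lemma}\label{lem jets}
At every point of $Q_1$ and for every $\gamma$,
\begin{equation}\label{bulk}
\big|J_{\gamma+e_0}-\mathsf A^{\alpha\beta}J_{\gamma+e_\alpha+e_\beta}\big|\le N_1K^{-1}\xi_\gamma^2W_\gamma\Phi.
\end{equation}
At every point of an interface in $Q_1$ and for every tangential $\gamma$,
\begin{equation}\label{trans}
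[J_\gamma]=0,\qquad\big|[\mathsf A^{d\beta}J_{\gamma+e_\beta}]\big|\le N_1K^{-1}\xi_\gamma W_\gamma\Phi.
\end{equation}
\end{lemma}

\begin{proof}
Fix $z$ and write $U=u^{H_z}$. Let $a\in G^s(N)$, and let $\mu$ be a multi-index with $\mu_0=0$ and $|\mu|\le2$. By Lemma \ref{lem weights} (i), $W_{\gamma-\sigma+\mu}\le N_1\xi_\gamma^{|\mu|}W_{\gamma-\sigma}$ for $\sigma\le\gamma$. Leibniz's rule and \eqref{leibniz} then give, at $(z',0)$,
\begin{equation}\label{product}
\big|\partial^\gamma(a\,\partial^\mu U)-aJ_{\gamma+\mu}\big|\le N_1\xi_\gamma^{|\mu|}W_\gamma\Phi\sum_{\sigma\ne0}(N/K)^{|\sigma|}\le N_1K^{-1}\xi_\gamma^{|\mu|}W_\gamma\Phi.
\end{equation}
We also have $|J_{\gamma+\mu}|\le N_1\xi_\gamma^{|\mu|}W_\gamma\Phi$. By \eqref{leibniz} with $\sigma=\gamma$, the $\gamma$-th derivative of a function in $F\cdot G^s(N)$ is at most $NW_\gamma\Phi$.

Now write the equation for $U$ in nondivergence form in a layer and apply $\partial^\gamma$. The leading term is handled by \eqref{product}. The lower-order terms and the data contribute at most $N_1\xi_\gamma W_\gamma\Phi$. Since $\xi_\gamma\ge K$, we obtain \eqref{bulk}.

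If $z$ lies on an interface, then $H_z$ is that interface. Hence $U$ and the $d$-th component of its flux $A^{d\beta}D_\beta U+B^dU-g_d$, written with the transformed coefficients, have no jump across $\{y=0\}$. Applying a tangential $\partial^\gamma$ and arguing in the same way gives \eqref{trans}.
\end{proof}

The next lemma is the main step.

\begin{lemma}\label{lem gain}
If $K$ is sufficiently large in terms of $\Lambda$, $L$, and $N$, then
$$|J_\gamma|\le NL^{-1/2}\,W_\gamma\Phi\quad\text{in }Q_1$$
for all $\gamma\ne0$ with $\gamma_d\le1$.
\end{lemma}

\begin{proof}
By continuity it suffices to work at a point $z_0=(t_0,x_0)$ that is not on an interface. Fix a \emph{tangential} multi-index $\gamma$, and put
$$H=H_{z_0},\qquad W=W_\gamma(z_0),\qquad\xi=\xi_\gamma(z_0),\qquad r=L/\xi.$$
On $P:=P_1'\times(-2,2)$ we define, layer by layer,
$$v(t,x)=\frac1{W\Phi}\,(\partial^\gamma u^H)\big(t_0+r^2t,\ x_0'+rx',\ rx^d\big).$$

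{\bf Step 1. The function $v$ almost solves a transmission problem.}
Let $z$ be the point in the original variables that corresponds to a point of $P$. Then
$$|z-z_0|\le Nr\le\frac{NL\,\delta(z_0)}{K(|\gamma|+1)}.$$
Therefore $z\in Q_1$. Moreover, for $|\mu|\le3$ we have $W_{\gamma+\mu}(z)\le2W_{\gamma+\mu}(z_0)$ and $\xi_{\gamma+\mu}(z)\le N\xi$, and the first bound also holds for all smaller multi-indices.

The function $E=H_z-H$ satisfies \eqref{diff leaves} and $|E(z')|\le2r$. Let $\psi$ be the Taylor series of $u^{H_z}$ at $(z',0)$. Then $\psi^E$ is the Taylor series of $u^H$ at the point corresponding to $z$. Since $\xi_{\gamma+\mu}(z)|E(z')|\le NL$, Lemmas \ref{lem leaf} (i) and \ref{lem weights} (i) give
\begin{equation}\label{compare}
\Big|\partial^\mu v-\frac{r^{\langle\mu\rangle}J_{\gamma+\mu}(z)}{W\Phi}\Big|\le N_1K^{-1/2}\qquad\text{for }|\mu|\le3.
\end{equation}
In particular,
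\begin{equation}\label{v bounds}
|v|\le3,\qquad|\partial^\mu v|\le N_1\quad\text{for }|\mu|\le3,\qquad\text{in each layer of }P.
\end{equation}

In the new variables the interfaces are the graphs of
$$\tilde h_l(t,x')=r^{-1}(h_l-H)(t_0+r^2t,\ x_0'+rx').$$
From now on we keep only those that meet $P_1$. For them, $|\tilde h_l|\le N$ on $P_1'$. By \eqref{glaeser} and scaling, their derivatives of orders one to three are at most $N\sqrt r\le N_1K^{-1/2}$. Hence $|\tilde h_l|<2$ on $P_1'$.

Let $\bar A$ be the piecewise constant coefficient which, in each layer, equals the value at $(z_0',0)$ of the extension of $A^H$ from that layer. By \eqref{glaeser}, $|\mathsf A(z)-\bar A|\le N\sqrt r$. Let $\mathbf n^l=(-D_{x'}\tilde h_l,1)$, and define on $P_1'$ the jumps across the $l$-th interface
$$\varphi_l=[v],\qquad\phi_l=[\mathbf n^l_\alpha\bar A^{\alpha\beta}D_\beta v].$$
Combining Lemma \ref{lem jets}, \eqref{compare}, and \eqref{v bounds}, we obtain
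\begin{equation}\label{defects}
\big|-v_t+\bar A^{\alpha\beta}D_{\alpha\beta}v\big|\le N_1K^{-1/2}\ \text{ in each layer},\qquad|\varphi_l|+|\phi_l|\le N_1K^{-1/2}.
\end{equation}
By \eqref{v bounds}, $\|\varphi_l\|_{C^3}+\|\phi_l\|_{C^2}\le N_1$. Interpolation in $P_1'$ yields
\begin{equation}\label{jumps small}
\|\varphi_l\|_{C^2}+\|\phi_l\|_{C^1}\le N_1K^{-1/6}.
\end{equation}

{\bf Step 2. A Lipschitz bound for $v$.}
Let $\chi_l$ be the indicator function of $\{x^d>\tilde h_l\}$, and let $G=\sum_l\varphi_l\chi_l$. Taking derivatives layer by layer, put
$$\tilde g_\alpha=-\bar A^{\alpha\beta}D_\beta G+\delta_{\alpha d}\sum_l\phi_l\chi_l,\qquad\tilde f=-v_t+\bar A^{\alpha\beta}D_{\alpha\beta}v+G_t.$$
The function $\tilde v=v-G$ is continuous in $P_1$, and the normal component of $\bar AD\tilde v-\tilde g$ has no jumps. Since $\phi_l$ does not depend on $x^d$, it follows that $\tilde v$ is a weak solution of
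$$-\tilde v_t+D_\alpha(\bar A^{\alpha\beta}D_\beta\tilde v)=\Div\tilde g+\tilde f\qquad\text{in }P_1.$$
For large $K$, \eqref{v bounds}--\eqref{jumps small} show that $|\tilde v|\le4$ and that Lemma \ref{lem lip} applies with $F_1=1$ and $K_1=N$. The plane $\{x^d=0\}$ corresponds to the leaf $H$, so it lies inside a single layer. In that layer $G$ has $C^1$ norm at most $1$. We conclude that
\begin{equation}\label{v lip}
|Dv(0)|\le N,\qquad|v(t,0)-v(0,0)|\le N|t|^{1/2}\quad\text{for }-1/4<t\le0.
\end{equation}
It is essential that $N$ does not depend on $L$ or $\Lambda$.

{\bf Step 3. Conclusion.}
For $1\le\alpha\le d$, the first bound in \eqref{v lip} and Lemma \ref{lem weights} (i) give
$$|J_{\gamma+e_\alpha}(z_0)|=r^{-1}W\Phi\,|D_\alpha v(0)|\le NL^{-1}\xi W\Phi\le NL^{-1}W_{\gamma+e_\alpha}(z_0)\Phi.$$
Every multi-index with at least one space derivative and at most one derivative in $x^d$ has the form $\gamma+e_\alpha$ with $\gamma$ tangential.

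It remains to treat $\gamma=je_0$ with $j\ge1$. Put $\gamma^-=\gamma-e_0$. By Lemma \ref{lem weights} (i), $W\ge N^{-1}\xi^2W_{\gamma^-}(z_0)$. Let $z_1$ be the point that corresponds to $(-1/L,0)$. It lies on the leaf $H$, so
$$\Big|\int_{-1/L}^0v(t,0)\,dt\Big|=\frac{|J_{\gamma^-}(z_0)-J_{\gamma^-}(z_1)|}{r^2W\Phi}\le\frac{3W_{\gamma^-}(z_0)}{r^2W}\le\frac N{L^2}.$$
Together with the second bound in \eqref{v lip}, this gives $|v(0)|\le NL^{-1}+NL^{-1/2}$. Since $J_\gamma(z_0)=W\Phi\,v(0)$, the lemma is proved.
\end{proof}

\subsection{Proof of Proposition \ref{main prop}}

Let $\gamma_d\ge2$ and $\gamma^-=\gamma-2e_d$. By Lemma \ref{lem weights} (i),
$$W_\gamma\ge\Lambda^2\xi_{\gamma^-}^2W_{\gamma^-},\qquad W_{\gamma^-+e_0}\le N\Lambda^{-2}W_\gamma,\qquad W_{\gamma^-+e_\alpha+e_\beta}\le\Lambda^{-1}W_\gamma$$
for $(\alpha,\beta)\ne(d,d)$. The matrix $\mathsf A^{dd}$ is invertible, with inverse bounded by $N$. We solve \eqref{bulk}, written for $\gamma^-$, for $J_\gamma$ and get
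$$|J_\gamma|\le\big(N\Lambda^{-1}+N_1K^{-1}\big)W_\gamma\Phi.$$
We now fix $\Lambda$ and $L$ large, and then $K$ large, all depending only on $n,d,M,\nu,K_0,m$. The last estimate and Lemma \ref{lem gain} give $|J_\gamma|\le W_\gamma\Phi/2$ for all $\gamma\ne0$. Since $J_0=u$, $W_0=1$, and $\Phi<\infty$, we conclude that
$$\Phi\le2\Big(\sup_{Q_1}|u|+F\Big).$$
This bound does not depend on $\eta$. Letting $\eta\to0$ for each fixed $z$ and $\gamma$, we obtain
$$|J_\gamma(z)|\le2\Big(\sup_{Q_1}|u|+F\Big)W_\gamma(z),$$
where now $\eta=0$ in \eqref{weights}.

Finally, let $z\in Q_{1/2}$, so that $\delta(z)\ge1/2$. If $\psi$ is the Taylor series of $u^{H_z}$ at $(z',0)$, then the Taylor series of $u$ at $z$ is $\psi^{E}$ with $E=H_z$. By Lemma \ref{lem leaf} (ii),
$$|\partial^\gamma u(z)|\le N^{|\gamma|+1}\,(i+j)!\;j!\;\varkappa_1\cdots\varkappa_i\Big(\sup_{Q_1}|u|+F\Big).$$
Since $(i+j)!\le2^{i+j}i!\,j!$ and $\varkappa_1\cdots\varkappa_i\le\varkappa_i^i$, the proposition is proved. \qed

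\section{Optimality of the estimates}\label{sec lower}

\subsection{Proof of Theorem \ref{thm balls}}

In this subsection $N=N(d,a_0)$, and
$$\beta=\frac{a_0-1}{a_0+1}\in(-1,1)\setminus\{0\},\qquad b=\frac{d-2}{a_0+1}\in[0,d-2].$$

{\bf Step 1. One ball.}
Let $\cB$ be the unit ball centered at the origin, and let $a_\cB=1+(a_0-1)\chi_\cB$. The \emph{response} of $\cB$ to a function $\varphi$ that is harmonic near $\overline\cB$ is the solution $\psi$, vanishing at infinity, of
$$\Div(a_\cB D\psi)=-(a_0-1)\Div(\chi_\cB D\varphi)\qquad\text{in }\bR^d.$$
Fix a unit vector $e$. Let $Y_k$ be the homogeneous harmonic polynomial that is symmetric about the axis $\bR e$ and satisfies $Y_k(te)=t^k$. The response to a constant is zero. For $k\ge1$, the response to $Y_k$ equals $-\beta\frac{k}{k+b}Y_k$ in $\cB$, and it equals the Kelvin transform of this function outside $\cB$.

A \emph{dipole} at $y$ with direction $e'$ has the potential $(x-y)\cdot e'/|x-y|^d$. For a dipole at $Re$, $R>1$, with direction $-e$, this potential equals
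$$(R-t)^{1-d}=\sum_{k\ge0}\binom{k+d-2}{k}R^{-k-d+1}t^k$$
at the points $te\in\cB$. At $te$ with $t\ge1$, the response is therefore
\begin{equation}\label{image}
-\beta\sum_{k\ge1}\frac k{k+b}\binom{k+d-2}{k}R^{-k-d+1}t^{-k-d+2}=-\beta\int(t-\rho)^{1-d}\,dp_R(\rho),
\end{equation}
where
$$dp_R=R^{-d}\,\delta_{1/R}+(d-2-b)R^{b+1-d}\rho^b\chi_{(0,1/R)}\,d\rho.$$
To check \eqref{image}, expand in powers of $\rho$ and use $\int\rho^{k-1}dp_R=\frac{k+d-2}{k+b}R^{-k-d+1}$. An axially symmetric harmonic function is determined by its values on a segment of the axis. So outside $\cB$ the response is $-\beta$ times the potential of dipoles with direction $e$, distributed according to the \emph{positive} measure $p_R$.

{\bf Step 2. The solution.}
Let $\cB_l=B^+$ for even $l$ and $\cB_l=B^-$ for odd $l$. In coordinates centered at the center of $B^+$, let
$$\psi_0=-x^d|x|^{-d}\ \text{ outside }B^+,\qquad\psi_0=-\big(c_0|x|^{-d}+1-c_0\big)x^d\ \text{ in }B^+,$$
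where $a_0(1-dc_0)=1-d$. Then $\Div(a_{B^+}D\psi_0)=0$ away from the center. Let $\psi_{l+1}$ be the response of $\cB_{l+1}$ to $\psi_l$.

By Step 1 and induction, outside $\cB_l$ the function $(-\beta)^{-l}\psi_l$ is the potential of a positive measure $p_l$ of dipoles. They lie on the axis inside $\cB_l$ and point toward $\cB_{l+1}$. The point of the support of $p_l$ nearest to $\cB_{l+1}$ is an atom. Its mass is at least $3^{-dl}$, and its distance $d_l$ to $\cB_{l+1}$ satisfies
$$d_0=1+\varepsilon,\qquad d_{l+1}=\frac{d_l}{1+d_l}+\varepsilon.$$
The sequence $d_l$ decreases, and $1/d_{l+1}\le1/d_l+1$. If $d_l\ge3\sqrt\varepsilon$, then $d_{l+1}\le d_l-\frac29d_l^2$, so $1/d_{l+1}\ge1/d_l+2/9$. Hence
\begin{equation}\label{dl}
\frac1{l+1}\le d_l\le\max\Big\{3\sqrt\varepsilon,\ \frac9{2l}\Big\}\qquad\text{for }l\ge1.
\end{equation}

Let $m_l$ be the potential of $p_l$ at the point of $\overline{\cB_{l+1}}$ nearest to $\cB_l$. Taking $t=1$ in \eqref{image} and using $k/(k+b)\le1$, we see that the potential of $p_{l+1}$ at the same point is at most $m_l$. This potential decreases along the axis away from $\cB_{l+1}$. Thus $m_{l+1}\le m_l\le\dots\le m_0\le1$, and
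$$|D\psi_l|\le N|\beta|^l\,m_l/d_l\le N(l+1)|\beta|^l\qquad\text{in }\cB_{l+1}.$$
By the energy estimate, the same bound holds for $\|D\psi_{l+1}\|_{L_2(\bR^d)}$. Also, $\psi_{l+1}$ has mean zero on $\cB_{l+1}$. So $u=\sum_{l\ge0}\psi_l$ converges in $H^1(\{|x|<1/2\})$, with norm at most $N$. For $l\ge1$,
$$\Div(aD\psi_l)=(a_0-1)\Div\big(\chi_{\cB_{l+1}}D\psi_l-\chi_{\cB_l}D\psi_{l-1}\big),$$
and for $l=0$ the same holds in $\{|x|<1/2\}$ without the last term. The sum telescopes, so $\Div(aDu)=0$.

{\bf Step 3. The lower bound.}
In $B^-$ we write $u=\sum_{l\text{ even}}(\psi_l+\psi_{l+1})$. We parametrize the axis by $t$, with $t=0$ at the center of $B^-$ and $t=1$ at $(0',-\varepsilon/2)$. For even $l$, the power series of $\psi_l$ in $t$ has nonnegative coefficients. Adding $\psi_{l+1}$ multiplies the $k$-th coefficient, $k\ge1$, by
$$1-\frac{\beta k}{k+b}\ge\frac1{a_0+1}.$$
So no cancellation occurs, and we may keep only the nearest atom of a single $p_l$. This gives
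$$D_d^iu(0',-\varepsilon/2)\ge\frac{\beta^l\,3^{-dl}}{a_0+1}\;i!\;d_l^{-i-d+1}\qquad\text{for every even }l.$$
We take $l=2i$, use \eqref{dl}, and divide $u$ by $N$. The theorem is proved. \qed

\subsection{Proof of Theorem \ref{thm plane}}

The gap equals $(x^1)^m$ times a positive analytic function. After a dilation, Assumption \ref{ass gap} holds with $\varepsilon=0$, and Theorem \ref{thm2} with $s=1$ gives the upper bound.

For the lower bound we use the complex variable $z=x^1+\ii x^2$. Let $\Gamma_l$ be the graph of $h_l$, and let $S_l$ be the Schwarz reflection in $\Gamma_l$. It is an antiholomorphic involution near $0$ that fixes $\Gamma_l$ and exchanges its two sides. If $h_2-h_1=c_*(x^1)^m+\cdots$, with $c_*>0$, then $S_2(z)-S_1(z)=2\ii c_*\bar z^m+O(|z|^{m+1})$. Hence
$$T(z):=S_1\circ S_2(z)=z-2\ii c_*z^m+O(z^{m+1}).$$
The ray $\arg z=\pi/(2m-2)$ is a repelling direction of $T$. By the Leau--Fatou theorem \cite[\S10]{mil}, there is a backward orbit $z_k=T^{-k}(z_0)$ such that $k^{1/(m-1)}z_k$ converges to a nonzero point of this ray. Starting the orbit later if necessary, we may assume that it lies in a narrow sector around the ray and in a small disk on which $T$ is univalent. Set
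$$r_1=\frac{a_2-a_1}{a_2+a_1},\qquad r_3=\frac{a_2-a_3}{a_2+a_3},\qquad\lambda=r_1r_3,\qquad c_k=\lambda^k(T^{-k})'(z_0).$$
Note that $0<|\lambda|<1$.

{\bf Step 1. Asymptotics of the orbit.}
Solving for the coefficients one at a time, we find a polynomial $\mathcal P$ of degree $m-1$ and a constant $b$ such that $Z(z)=\mathcal P(1/z)+b\log z$ satisfies
$$Z(T^{-1}(z))=Z(z)+1+O(z^m),$$
with a holomorphic remainder. Since $\sum|z_k|^m<\infty$, the sequence $Z(z_k)-k$ converges. Differentiating the identity gives $Z'(z_{k+1})(T^{-1})'(z_k)=Z'(z_k)(1+O(z_k^{2m-1}))$. Therefore, for some constants $b',b''$ and $c\ne0$,
\begin{equation}\label{orbit}
\mathcal P(1/z_k)=k+b'\log k+b''+o(1),\qquad c_k=c\,\lambda^kz_k^m(1+o(1)).
\end{equation}

{\bf Step 2. The solution.}
Let
$$\phi(z)=\sum_{k\ge0}\frac{c_k}{z-z_k}.$$
The distance from $z_k$ to the closed region below $\Gamma_2$ is comparable to $|z_k|$, and $c_k$ decays exponentially. So $\phi$ and all its derivatives are bounded and continuous on that region near $0$. Since $c_kT'(z_k)=\lambda c_{k-1}$ and $T(z_k)=z_{k-1}$,
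$$q:=\phi-\lambda\,\phi\circ T=\frac{c_0}{z-z_0}+\sum_{k\ge1}c_k\Big(\frac1{z-z_k}-\frac{T'(z_k)}{T(z)-T(z_k)}\Big).$$
The terms in parentheses are holomorphic and uniformly bounded in a fixed disk. Thus $q$ extends holomorphically to a full neighborhood of $0$.

Put $U=\operatorname{Re}\phi$, $V=r_1U\circ S_1$, and $p=\operatorname{Re}q$. Then $U$ is harmonic below $\Gamma_2$, $V$ is harmonic above $\Gamma_1$, and $U=r_3V\circ S_2+p$. Define
$$u=\begin{cases}(1+r_1)U&\text{below }\Gamma_1,\\ U+V&\text{between }\Gamma_1\text{ and }\Gamma_2,\\ (1+r_3)V+\dfrac{a_3+a_2}{2a_3}\,p+\dfrac{a_3-a_2}{2a_3}\,p\circ S_2&\text{above }\Gamma_2.\end{cases}$$
Composition with $S_l$ preserves the values on $\Gamma_l$ and reverses the normal derivative. Also, $a_2(1-r_1)=a_1(1+r_1)$ and $a_2(1-r_3)=a_3(1+r_3)$. Hence $u$ and its flux are continuous across both interfaces, and $u$ is a Lipschitz weak solution near $0$. In the lowest layer, for $i\ge1$,
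$$\partial_z^iu(0)=-\tfrac12(1+r_1)\,i!\,M_{i+1},\qquad M_i:=\sum_{k\ge0}c_kz_k^{-i}.$$

{\bf Step 3. Growth of $M_i$.}
Suppose, to the contrary, that $|M_i|^{1/i}=o(i^{1/(m-1)})$. Choose $\tau_0\in\mathbb C$ with $\lambda\exp(\tau_0)=1$. Then choose an integer $i_0\ge0$ so large that
$$\mu:=\frac{i_0-m}{m-1}+\tau_0b'$$
has positive real part. By \eqref{orbit}, the function
$$\Psi(\tau)=\sum_{k\ge0}c_kz_k^{-i_0}\exp\big(\tau\mathcal P(1/z_k)\big)$$
is holomorphic in the half-plane $\operatorname{Re}\tau<\operatorname{Re}\tau_0$, which contains $0$. The derivative $\Psi^{(l)}(0)$ is a linear combination of the $M_i$ with $i\le i_0+(m-1)l$, and the absolute values of its coefficients sum to at most $C^l$. Hence $|\Psi^{(l)}(0)|^{1/l}=o(l)$, and $\Psi$ extends to an entire function.

On the other hand, let $\theta>0$. By \eqref{orbit}, the $k$-th term of $\Psi(\tau_0-\theta)$ equals
$$c'\,k^\mu(1+o(1))\exp\big(-\theta(k+O(\log k))\big)$$
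as $k\to\infty$, uniformly in $\theta$, with $c'\ne0$. Comparing with Riemann sums, we get
$$\theta^{\mu+1}\Psi(\tau_0-\theta)\to c'\int_0^\infty y^\mu\exp(-y)\,dy=c'\,\Gamma(\mu+1)\ne0\qquad\text{as }\theta\downarrow0.$$
So $\Psi$ is unbounded near $\tau_0$, which is a contradiction. The theorem is proved. \qed

\subsection{Proof of Theorem \ref{thm generic}}

Denote the interpolated interfaces by $h_l^\tau$. We can write $h_2^\tau-h_1^\tau=x'\cdot\mathcal M_\tau(x')x'$, where $\mathcal M_\tau(x')$ is symmetric, positive definite, and analytic in $(\tau,x')$ near $[0,1]\times\{0\}$. The analytic change of variables
$$y=\big(\mathcal M_\tau(x')^{1/2}x',\ x^d-h_1^\tau(x')\big)$$
maps the interfaces to $\{y^d=0\}$ and $\{y^d=|y'|^2\}$, which do not depend on $\tau$. It does not change the Gevrey order of a Taylor series at $0$.

In a small ball $\cB$ centered at $0$, the transformed coefficients are analytic in $(\tau,y)$ in each layer. They extend holomorphically to all $\tau$ in a connected complex neighborhood $\mathcal U$ of $[0,1]$. If $\mathcal U$ is thin, the resulting complex systems, viewed as real systems of twice the size, satisfy Assumption \ref{ass data} uniformly after a dilation.

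Let $u^1$ be the solution from Theorem \ref{thm balls} with $\varepsilon=0$, written in the variables $y$. For $n>1$ we take it as the first component and set the others equal to zero. For $\tau\in\mathcal U$, let $u^\tau\in H^1(\cB)$ solve the system with parameter $\tau$ and the boundary values of $u^1$. By the Lax--Milgram lemma, $u^\tau$ is bounded and holomorphic in $\tau$, and it is real for real $\tau$. Theorem \ref{thm1} gives
$$|D^iu^\tau|\le N^{i+1}(i!)^2$$
in the lowest layer near $0$, uniformly in $\tau$. At interior points of this layer, $D^iu^\tau$ is holomorphic in $\tau$. By uniform convergence, so is $D^iu^\tau(0)$.

The functions
$$v_i(\tau)=\frac{\log|D^iu^\tau(0)|}{i\log i},\qquad i\ge2,$$
are therefore subharmonic or identically $-\infty$, and they are uniformly bounded above. Their upper limit $v$ satisfies $v\le2$, and $v(1)=2$ by Theorem \ref{thm balls}. By the Brelot--Cartan theorem \cite[\S3.4]{ran}, the upper semicontinuous regularization $v^*$ is subharmonic and coincides with $v$ outside a polar set. Since $v^*\le2$ and $v^*(1)=2$, the maximum principle gives $v^*\equiv2$. Thus $v=2$ outside a polar set, and the theorem is proved. \qed

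\section{Appendix}

Here we prove Lemma \ref{lem crude}. Constants denoted by $C$ may depend on $u$ and on the gaps, but not on the order of differentiation.

By compactness it suffices to work near one point. There is at most one interface nearby, and we flatten it. Smoothness up to a single flat interface is classical: one takes difference quotients in $(t,x')$ and then uses the equation; cf.\ \cite[Chapter III]{lsu}. Let $0\le\zeta\le1$ be a smooth cutoff function equal to $1$ near the point. Let $\|\cdot\|$ denote the $L_2$ norm, and set
\begin{align*}
E_k&=\max\big\{\|\zeta^{2k+2}D\partial^\gamma u\|+\|\zeta^{2k+1}\partial^\gamma u\|:\ \gamma\text{ tangential},\ |\gamma|=k\big\},\\
I_k&=C^{k+1}(k!)^2+\sum_{l=1}^k\binom kl C^{l+1}(l!)^2E_{k-l}.
\end{align*}

Let $\gamma$ be tangential with $|\gamma|=k\ge1$. Then $v=\partial^\gamma u$ solves the same system with new data $g_\gamma,f_\gamma$. By Leibniz's rule, $\|\zeta^{2k}g_\gamma\|+\|\zeta^{2k}f_\gamma\|\le I_k$. Put $X=\|\zeta^{2k+1}v\|$. Testing with $\zeta^{4k+4}v$ gives
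$$\|\zeta^{2k+2}Dv\|\le C(kX+I_k).$$
If $\gamma$ contains a space derivative, then $X\le E_{k-1}$. Otherwise we test the equation for $\partial^{\gamma-e_0}u$ with $\zeta^{4k+2}v$ and obtain
$$X^2\le C(E_{k-1}+I_{k-1})\big(\|\zeta^{2k+2}Dv\|+kX\big)\le CI_k(kX+I_k).$$
In both cases $E_k\le Ck^2I_k$. For $1\le l\le k$ we have $k^2\binom kl(l!)^2((k-l)!)^4\le(k!)^4$. By induction, $E_k\le C_1^{k+1}(k!)^4$ for a sufficiently large $C_1$.

This bounds all derivatives with $\gamma_d\le1$. On each side of the interface, the equation expresses $D_d^2u$ through the data, $u_t$, and spatial derivatives of order at most two that contain at most one $D_d$. Leibniz's rule and induction on $|\gamma|$ and $\gamma_d$ then give
$$\|\partial^\gamma u\|_{L_2}\le C_2^{|\gamma|+1}C_3^{\gamma_d}(|\gamma|!)^4$$
on each side near the point, for sufficiently large $C_2$ and $C_3$. The lemma follows from the Sobolev embedding theorem after returning to the original variables. \qed

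\end{document}
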